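# Minimax Testing for Principal Components in Any Dimension and for Any Spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a Gaussian sample of size $n$ in dimension $p$, we test whether a given direction, or a given $k$-dimensional subspace, is the principal one. We construct a test that meets its nominal level for every $n$, every $p$ and every null covariance matrix, however small the eigengap. For a principal direction, this single test attains the minimax separation rate over every class defined by upper bounds on the eigenvalue ratios. The upper and lower bounds match up to constants free of $n$, $p$ and the spectrum, and up to a factor $1\pm\delta$ in the sample size. The same holds for subspaces whose relative eigengap exceeds a constant multiple of $\sqrt{k/n}$. The rate is the sum of two explicit terms. The first is the one suggested by perturbation theory. The second, which is invisible in single-spiked models, appears below the Baik–Ben Arous–Péché threshold and can make the rate jump by a power of $n$. That threshold is also the sharp boundary for the existence of tests that are consistent against all directions.

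## 1. Introduction

Principal component analysis summarizes a $p$-variate distribution by the leading eigenvectors of its covariance matrix $\Sigma=\sum_{i=1}^p\lambda_i\theta_i\theta_i^\top$, where $\lambda_1\ge\dots\ge\lambda_p$. Its basic confirmatory question is whether $\theta_1$ equals a given unit vector, or whether $\theta_1,\dots,\theta_k$ span a given subspace. For fixed $p$ and fixed eigenvalues, tests were provided by Anderson (1963), Tyler (1981) and Hallin, Paindaveine and Verdebout (2010).

Paindaveine, Remy and Verdebout (2020a) studied this question under *weak identifiability*, that is, when $\lambda_1/\lambda_2\to1$. For fixed $p$ and single-spiked spectra, they showed that Anderson's test can fail badly, whereas the test of Hallin et al. stays valid and keeps optimality properties. Sign tests were treated in Paindaveine, Remy and Verdebout (2020b). In high dimensions, however, neither Gaussian test is usable: with $n=200$ and $p=100$, the better one rejected a true null hypothesis in over 92% of their simulations at nominal level 5%. They left open the construction of a high-dimensional test that is robust to weak identifiability.

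Existing high-dimensional procedures are of two kinds. The first kind approximates the distribution of the sample projector in regimes where it is consistent (Koltchinskii and Lounici, 2017; Naumov, Spokoiny and Ulyanov, 2019; Silin and Fan, 2020; Jirak and Wahl, 2024). The second kind assumes a spiked model, either with well-separated spikes (Bao et al., 2022) or with possibly weak ones (Ley, Paindaveine and Verdebout, 2015; Hu, Yang and Han, 2024). Dinh, Le and Ho (2026) allow vanishing gaps within a bounded leading block when the effective rank is $o(n)$, but address estimation and eigenvalue multiplicity. To our knowledge, it was not known which alternatives can be detected when the spectrum is general.

We answer this question. To describe the answer for $k=1$, fix any numbers $1>\rho_1\ge\dots\ge\rho_{p-1}>0$ and consider the covariance matrices with $\lambda_{j+1}\le\rho_j\lambda_1$ for all $j$. The smallest detectable squared angle between $\theta_1$ and its null value is of order

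$$
\frac1n\Big(\sum_j\frac{\rho_j^2}{(1-\rho_j)^4}\Big)^{1/2}+\frac{\eta}{\sqrt n\,(1-\rho_1)^2},\tag{1.1}
$$

where $\eta$ is the smallest nonnegative number such that $\sum_j\rho_j^2/(1+\eta-\rho_j)^2\le n$. One test attains this rate for all $\rho$ simultaneously, and its level is guaranteed over the whole null hypothesis.

The number $1+\eta$ is the threshold of Baik, Ben Arous and Péché (2005), or BBP threshold, in the form given for general spectra by Bai and Yao (2012). Thus $\eta$ measures by how much $\lambda_1$ falls short of producing a sample outlier. When $\eta>0$, the data do not reveal the directions whose variance competes with $\lambda_1$, and a rotation of $\theta_1$ toward them must be sought among many noise directions. The second term in (1.1) is the cost of this search.

Several ingredients are classical. Testing for an eigenvector through a regression goes back to Mallows (1961). Conditioning is a standard remedy for weak instruments (Moreira, 2003), and we calibrate by ranks as in Dwass (1957). Our statistics resemble the regularized Hotelling statistic of Chen et al. (2011), except that the resolvent is evaluated to the right of the spectrum. The lower bounds use random-sign priors (see Laurent, Loubes and Marteau, 2012) and the contiguity of subcritical spikes (Onatski, Moreira and Hallin, 2013; Perry et al., 2018; El Alaoui and Jordan, 2018).

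Section 2 reduces the problem and states a resolvent estimate that holds for arbitrary spectra. Section 3 defines the test and establishes its level. Section 4 contains the power bound and the matching lower bounds. Section 5 treats examples and Section 6 concludes. Proofs are in the appendices.

## 2. Preliminary results

Let $X$ be an $n\times p$ matrix with independent $\mathcal N(0,\Sigma)$ rows, where $\Sigma$ is positive definite. An unknown mean can be removed by an orthogonal transformation of the rows, at the cost of one observation. Fix a subspace $\mathcal V_0$ of dimension $k$, with $1\le k<p$, and put $d:=p-k$. In an orthonormal basis whose first $k$ vectors span $\mathcal V_0$, write $X=(Y,W)$ and partition $\Sigma$ accordingly. Define

$$
B:=\Sigma_{21}\Sigma_{11}^{-1},\qquad \Omega:=\Sigma_{22}-B\Sigma_{11}B^\top,\qquad \sigma:=\lambda_{\min}(\Sigma_{11}),
$$

and let $\nu_1\ge\dots\ge\nu_d$ be the eigenvalues of $\Omega$. The null hypothesis says that $\mathcal V_0$ is spanned by eigenvectors of the $k$ largest eigenvalues, ties being allowed. Equivalently,

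$$
\mathcal H_0:\quad B=0\ \text{ and }\ \nu_1\le\sigma .
$$

A test $\phi$ has level $\alpha$ if $\mathrm E_\Sigma[\phi]\le\alpha$ for all $\Sigma\in\mathcal H_0$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm, and we identify scalars with multiples of the identity.

Let $m$ be a positive integer such that $N:=n-(m+1)k>0$. A QR decomposition provides an orthogonal matrix $O=O(Y)$ for which $O^\top Y$ is a $k\times k$ block $U$ followed by zero rows. Split $O^\top W$, from top to bottom, into blocks $\Xi_0,\Xi_1,\dots,\Xi_m$ of $k$ rows each and a last block $Z$ of $N$ rows.

**Lemma 2.1.** *For every $\Sigma$, the rows of $\Xi_0-UB^\top,\Xi_1,\dots,\Xi_m$ and $Z$ are independent $\mathcal N(0,\Omega)$ vectors, and they are independent of $Y$.*

So $\Xi_0$ carries the signal, $\Xi_1,\dots,\Xi_m$ are exact null replicates, and $Z$ can be used to learn about $\Omega$. Let $\ell_1\ge\dots\ge\ell_N$ be the eigenvalues of $K:=ZZ^\top$. For $z>\ell_1$, put $R(z):=(z-K)^{-1}$ and

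$$
A_1(z):=I_d+Z^\top R(z)Z,\qquad A_2(z):=Z^\top R(z)^2Z,
$$

$$
\hat\omega(z):=\frac1{\operatorname{tr}R(z)},\qquad \hat r(z):=\frac{(\operatorname{tr}R(z))^2}{N\operatorname{tr}R(z)^2}.
$$

The matrices $A_1$ and $A_2$ are nonincreasing in $z$ for the Loewner order. The functions $\hat\omega(z)$, $(z-\ell_1)/\hat\omega(z)$ and $\hat r(z)$ are nondecreasing, the last one because $(\operatorname{tr}R^2)^2\le\operatorname{tr}R\,\operatorname{tr}R^3$. Their limits at infinity are $\infty$, $N$ and $1$. Moreover, $\hat\omega'=1/(N\hat r)$.

On the population side, define for $\omega>\nu_1$

$$
\psi(\omega):=N\omega+\sum_{j=1}^d\frac{\omega\nu_j}{\omega-\nu_j},\qquad q(\omega):=\frac1N\sum_{j=1}^d\frac{\nu_j^2}{(\omega-\nu_j)^2},
$$

so that $\psi'=N(1-q)$.

**Lemma 2.2.** *Fix $\delta,\xi\in(0,1)$. There are positive constants $c_0$, $C_0$ and $L_0\ge2C_0$, depending only on $\delta$ and $\xi$, with the following property. Call $\omega>\nu_1$ regular if*

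$$
q(\omega)\le1-\delta/16\qquad\text{and}\qquad\omega-\nu_1\ge L_0\,\omega/\sqrt N .
$$

*Let $\omega$ be regular and let $M$ be a deterministic positive semidefinite matrix. With probability at least $1-\xi$, the following hold at $z=\psi(\omega)$:*

(i) $c_0N(\omega-\nu_1)\le z-\ell_1\le2N(\omega-\nu_1)$;

(ii) $|\hat\omega(z)-\omega|\le C_0\omega/\sqrt N\le(\omega-\nu_1)/2$ *and* $|\hat r(z)-1+q(\omega)|\le\delta/32$;

(iii) $\operatorname{tr}(A_1M)\ge\frac14\operatorname{tr}\big(\omega(\omega-\Omega)^{-1}M\big)$ *and* $N\operatorname{tr}(A_2M)\ge\frac14\operatorname{tr}\big(\Omega(\omega-\Omega)^{-2}M\big)$;

(iv) $N^{a-1}\|\Omega^{1/2}A_a\Omega^{1/2}\|_F\le C_0\,\omega\,\|\Omega(\omega-\Omega)^{-a}\|_F$ *for* $a=1,2$.

The lemma restricts neither $d$ nor $\operatorname{tr}\Omega$. Dimension-free resolvent estimates to the left of the spectrum were obtained by Cheng and Montanari (2024). Here we need to approach its right edge.

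## 3. Null results

Fix $\alpha,\delta\in(0,1)$ and $L>0$, and take $m:=\lceil3/\alpha\rceil$. If $N\le L^2k$, none of the tests below rejects. Otherwise, put

$$
\hat\sigma:=\big(1+L\sqrt{k/n}\big)\,\lambda_{\min}(Y^\top Y/n),
$$

and let $\hat z$ be the smallest $z>\ell_1$ such that

$$
\hat r(z)\ge\delta/8,\qquad z-\ell_1\ge L\sqrt N\,\hat\omega(z),\qquad\hat\omega(z)\ge\hat\sigma.\tag{3.1}
$$

By the monotonicity properties in Section 2, (3.1) holds exactly on the half-line $[\hat z,\infty)$. The third condition aims the resolvent at the hypothesized principal eigenvalue. The first two keep it far enough from the spectrum to be reliable.

For $a=1,2$ and $i=0,\dots,m$, let $Q_{a,i}:=\operatorname{tr}\big(\Xi_iA_a(\hat z)\Xi_i^\top\big)$. Let $\hat\nu:=\hat\omega(\hat z)-L(\hat z-\ell_1)/N$. Our test is $\phi^*:=\max(\phi_1,\phi_2,\phi_3)$, where

$$
\phi_a:=\mathbb I\Big[Q_{a,0}>\max_{1\le i\le m}Q_{a,i}\Big]\quad(a=1,2),\qquad\phi_3:=\mathbb I[\hat\nu>\hat\sigma].
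$$

The tests $\phi_1$ and $\phi_2$ check that $\mathcal V_0$ is invariant under $\Sigma$. The test $\phi_3$ checks that it carries the largest eigenvalues.

**Theorem 3.1.** *Fix $\alpha,\delta\in(0,1)$. For every $L>0$, the test $\max(\phi_1,\phi_2)$ has level $2\alpha/3$. If $L$ exceeds a constant depending only on $\alpha$ and $\delta$, then*

$$
\sup_{\Sigma\in\mathcal H_0}\mathrm E_\Sigma[\phi^*]\le\alpha\qquad\text{for all }n,\ p\text{ and }k.
$$

Inverting $\phi^*$ therefore gives a confidence region for the principal subspace whose coverage is at least $1-\alpha$ for every $\Sigma$ and every sample size.

## 4. Non-null and optimality results

Call $\rho=(\rho_1,\dots,\rho_d)$ a *profile* if $1>\rho_1\ge\dots\ge\rho_d>0$, and let

$$
\mathcal C(\rho):=\{\Sigma:\ \lambda_{k+j}\le\rho_j\lambda_k\ \text{ for }j=1,\dots,d\}.
$$

Every $\Sigma$ with $\lambda_k>\lambda_{k+1}$ belongs to the class given by its own eigenvalue ratios. Define

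$$
g:=1-\rho_1,\qquad n_\rho:=\sum_j\frac{\rho_j^2}{(1-\rho_j)^2},\qquad F_\rho:=\Big(\sum_j\frac{\rho_j^2}{(1-\rho_j)^4}\Big)^{1/2},
$$

and, for $u>0$,

$$
\eta_\rho(u):=\min\Big\{\eta\ge0:\sum_j\frac{\rho_j^2}{(1+\eta-\rho_j)^2}\le u\Big\},\qquad
\varepsilon_\rho^2(u):=\sqrt k\,\Big(\frac{F_\rho}u+\frac{\eta_\rho(u)}{\sqrt u\,g^2}\Big).
$$

Note that $\eta_\rho(u)=0$ if and only if $u\ge n_\rho$. Thus $n_\rho$ is the BBP sample size.

Let $\varphi_1,\dots,\varphi_k$ be the principal angles between $\mathcal V_0$ and the span of $\theta_1,\dots,\theta_k$. As in the $\sin\Theta$ and $\sin2\Theta$ theorems of Davis and Kahan (1970), we use two measures of separation,

$$
D:=\sum_{i=1}^k\sin^2\varphi_i\qquad\text{and}\qquad\tilde D:=\sum_{i=1}^k\sin^2\varphi_i\cos^2\varphi_i .
$$

They agree within a factor of two when no angle exceeds $\pi/4$. Only $D$ counts right angles as departures from $\mathcal H_0$.

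**Theorem 4.1.** *Fix $\alpha,\beta,\delta\in(0,1)$, and let $L$ exceed a constant depending only on these numbers. There is a constant $C=C(\alpha,\beta,\delta,L)$ such that the following holds for all $n,p,k,\rho$ with $ng^2\ge Ck$. For $\Sigma\in\mathcal C(\rho)$, we have $\mathrm E_\Sigma[\phi^*]\ge1-\beta$ in each of two cases:*

(i) $\tilde D\ge C\varepsilon_\rho^2((1-\delta)n)$;

(ii) $n_\rho\le(1-\delta)n$ *and* $D\ge C\varepsilon_\rho^2((1-\delta)n)$.

The test does not use $\rho$. The next theorem shows that no test can do essentially better, even one designed for a particular $\rho$.

**Theorem 4.2.** *Fix $\delta,\xi\in(0,1)$. There are positive constants $c$ and $C$, depending only on $\delta$ and $\xi$, such that the following holds for all $n,p,k,\rho$ with $ng^2\ge Ck$ and for every level-$\alpha$ test $\phi$.*

(i) *Some $\Sigma\in\mathcal C(\rho)$ satisfies $\tilde D\ge c\min\{1,\varepsilon_\rho^2((1+\delta)n)\}$ and $\mathrm E_\Sigma[\phi]\le\alpha+\xi$.*

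(ii) *If $n_\rho\ge(1+\delta)n$, then some $\Sigma\in\mathcal C(\rho)$ satisfies $D=1$ and $\mathrm E_\Sigma[\phi]\le\xi+2\delta^{-1/4}\sqrt\alpha$.*

For a single direction, the condition $ng^2\ge Ck$ can be dropped. Let $e_n^*(\rho)$ be the infimum of those $e>0$ for which some level-$\alpha$ test has power at least $1-\beta$ at every $\Sigma\in\mathcal C(\rho)$ with $\tilde D\ge e$.

**Corollary 4.1.** *Let $k=1$ and fix $\alpha,\beta,\delta\in(0,1)$ with $\alpha+\beta<1$. There are positive constants $c,C,n_0$, depending only on $\alpha,\beta,\delta$, such that for all $n\ge n_0$, all $p$ and all profiles $\rho$,*

$$
c\min\{1,\varepsilon_\rho^2((1+\delta)n)\}\ \le\ e_n^*(\rho)\ \le\ C\min\{1,\varepsilon_\rho^2((1-\delta)n)\}.
$$

Paindaveine et al. (2020a) observed that the test of Hallin et al. has no asymptotic power when $\theta_1$ is orthogonal to its null value. We can now say when this defect is avoidable.

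**Corollary 4.2.** *Let $p$, $k$ and $\rho$ depend on $n$ in such a way that $ng^2/k\to\infty$ and $n_\rho/n\to\gamma\in[0,\infty]$. Fix $e\in(0,1]$. Tests of $\mathcal H_0$ against $\{\Sigma\in\mathcal C(\rho):D\ge e\}$ whose two maximal error probabilities tend to zero exist if $\gamma<1$ and do not exist if $\gamma>1$.*

## 5. Examples

We take $k=1$ and apply Corollary 4.1 to the profiles of three spectra.

**One spike.** For the spectrum $(1+v,1,\dots,1)$, we have $\eta_\rho(u)\le\rho_1\sqrt{d/u}$. The second term of the rate then never exceeds the first, and

$$
e_n^*(\rho)\asymp\min\Big\{1,\frac{(1+v)\sqrt p}{nv^2}\Big\}.
$$

For fixed $p$ and bounded $v$, this is the squared contiguity rate found by Paindaveine et al. (2020a). The rate does not change at the BBP threshold.

**Two close spikes.** Take the spectrum $\big(1+v,(1+v)(1-n^{-a}),1,\dots,1\big)$, with fixed $v>0$ and $a\in(0,1/2)$, and let $p/n\to y\in(0,\infty)$. Then $n_\rho/n\to y/v^2$ and $F_\rho\asymp n^{2a}+\sqrt n$. Choosing $\delta$ small gives

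$$
e_n^*(\rho)\asymp\begin{cases}n^{-1/2}+n^{2a-1}&\text{if }v>\sqrt y,\\[1mm] \min\{1,n^{2a-1/2}\}&\text{if }v<\sqrt y.\end{cases}
$$

For $a=1/4$, angles of order $n^{-1/4}$ are detectable just above the threshold. Just below it, some angles of constant order are not. The jump is produced by the interaction of a small gap with a high dimension.

**Power laws.** For $\lambda_j=j^{-a}$ with fixed $a>1/2$, the quantities $n_\rho$, $F_\rho$ and $g$ are of order one. Hence $e_n^*(\rho)\asymp1/n$ uniformly in $p$, and Theorem 4.1(ii) covers right angles as well. For $a\le1$, this includes models whose effective rank $\operatorname{tr}\Sigma/\lambda_1$ is arbitrarily larger than $n$.

## 6. Wrap up and perspectives

For Gaussian data, one test for a principal direction is valid in every dimension and under every degree of identifiability, and it is minimax rate-optimal for every profile. The rate predicted by perturbation theory is correct above the BBP threshold. Below it, that prediction can be wrong by a power of $n$.

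Several questions remain. We have not computed the constants. In particular, the level of $\phi_3$, unlike that of $\phi_1$ and $\phi_2$, rests on a value of $L$ that is only shown to exist. The bounds do not resolve the critical window $n\sim n_\rho$, nor the regime $ng^2<Ck$ for growing $k$. The lower bounds concern the classes $\mathcal C(\rho)$ rather than alternatives with one exactly prescribed spectrum. Finally, Lemma 2.1 uses Gaussianity, so elliptical distributions would need another calibration.

## Appendix A. Technical proofs for Section 2

**Proof of Lemma 2.1.** Gaussian regression gives $W=YB^\top+\tilde W$, where $\tilde W$ is independent of $Y$ and has independent $\mathcal N(0,\Omega)$ rows. Conditionally on $Y$, the matrix $O^\top\tilde W$ has the distribution of $\tilde W$. ∎

**Proof of Lemma 2.2.** Put $\epsilon:=\delta/16$ and $c_0:=\epsilon^2/32$. By scaling and rotation, assume that $\omega=1$ and that $\Omega$ is diagonal. The columns of $Z$ are then $Z_j=\sqrt{\nu_j}\,G_j$, with independent standard normal $N$-vectors $G_j$. Write

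$$
t_j:=\frac{\nu_j}{1-\nu_j},\qquad S_i:=\sum_jt_j^i,\qquad q:=q(1),
$$

with $\nu_j=t_j=0$ for $j>d$. Thus $1+t_j=1/(1-\nu_j)$, $z=N+S_1$ and $S_2=Nq\le N$.

Consider any sequence of problems along which $q\le1-\epsilon$ and $1+t_1=o(\sqrt N)$. We show that the assertions hold with probability tending to one, with $C_0$ replaced by $O_{\rm P}(1)$. This suffices, because counterexamples with $L_0=2C_0\to\infty$ would form such a sequence. Constants $C$ depend only on $\epsilon$. We will use that, for a standard normal vector $G$ and a symmetric matrix $A$,

$$
\mathrm E(G^\top AG-\operatorname{tr}A)^4\le60\|A\|_F^4.\tag{A.1}
$$

*Step 1: upper bounds on the eigenvalues.* We use a comparison in the style of Gordon (1985); see Han (2022) for its use with sample covariance matrices. Slepian's (1962) inequality states that, of two centered Gaussian processes with equal variances, the one with pointwise larger covariances has the stochastically smaller supremum. Let $\gamma_0\in\mathbb R$, $\gamma\in\mathbb R^d$ and $G\in\mathbb R^N$ be standard normal and independent of each other and of $Z$. For unit vectors $u$ and $v$, compare

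$$
u^\top Zv+\gamma_0\|\Omega^{1/2}v\|\qquad\text{and}\qquad\|\Omega^{1/2}v\|\,G^\top u+\gamma^\top\Omega^{1/2}v .
$$

The variances agree. The covariance of the first process exceeds that of the second by $(1-u^\top\tilde u)\big(\|\Omega^{1/2}v\|\|\Omega^{1/2}\tilde v\|-v^\top\Omega\tilde v\big)\ge0$.

For $s>\nu_1$, we have $v^\top\Omega v+v^\top(s-\Omega)v=s$. By the Cauchy–Schwarz inequality, the square of the second process is therefore at most $s\big(\|G\|^2+\gamma^\top\Omega(s-\Omega)^{-1}\gamma\big)$, which has mean $\psi(s)$. Restricting to $\gamma_0\ge0$ and using (A.1), we obtain

$$
\mathrm P[\ell_1>\psi(s)+y]\le120\,s^4N^2(1+q(s))^2/y^4,\qquad y>0.\tag{A.2}
$$

Also, if $0\le h\le\epsilon(1-\nu_1)/8$, then $q(1-h)\le q/(1-\epsilon/8)^2$, so that

$$
q(1-h)\le1-\epsilon/2\qquad\text{and}\qquad\psi(1-h)\le z-\epsilon Nh/2.\tag{A.3}
$$

By Weyl's inequality, $\ell_i\le\|\sum_{j\ge i}Z_jZ_j^\top\|$. Apply (A.2) and (A.3) to these columns only, with $h=\epsilon(1-\nu_i)/8$. This gives

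$$
\mathrm P[z-\ell_i<c_0N(1-\nu_i)]\le C(1+t_i)^4/N^2 ,
$$

which is trivial for $i>d$. Since $\sum_{i\le N}(1+t_i)^2\le4N$, these probabilities sum to $O((1+t_1)^2/N)=o(1)$. Hence the event

$$
E:=\{z-\ell_i\ge c_0N(1-\nu_i)\text{ for all }i\le N\}
$$

has probability tending to one. This proves the lower bound in (i). On $E$, writing $R=R(z)$,

$$
\|R\|=o(N^{-1/2}),\qquad\operatorname{tr}R^2\le C/N,\qquad\operatorname{tr}R^4\le C(N+S_4)/N^4.\tag{A.4}
$$

For an index set $J$, let $R^{(J)}$ and $E^{(J)}$ be obtained from $R$ and $E$ by deleting the columns in $J$ from $Z$, with $z$ and the thresholds unchanged. Then $E\subset E^{(J)}$, the event $E^{(J)}$ is independent of the deleted columns, and $R^{(J)}$ satisfies (A.4) on $E^{(J)}$. Moments involving $R^{(J)}$ are bounded below by replacing $\mathbb I_E$ with $\mathbb I_{E^{(J)}}$ and integrating over the deleted columns first.

*Step 2: an upper bound on $x:=\operatorname{tr}R$.* Fix $T\ge2/\sqrt\epsilon$ and put $h=T/\sqrt N$. Append to $Z$ an independent column $\sqrt{1-2h}\,G_0$. This adds at most $\sqrt N/T$ to $\psi(1-h)$ and at most $1/T^2$ to $q(1-h)$. By (A.3), the new value of $\psi(1-h)$ is eventually at most $z-\epsilon T\sqrt N/4$. By (A.2), $K+(1-2h)G_0G_0^\top\preceq z$ with probability at least $1-C/T^4$. On $E$, this implies $(1-2h)G_0^\top RG_0\le1$. Since $G_0^\top RG_0=x+O_{\rm P}(N^{-1/2})$ by (A.4), and $T$ is arbitrary,

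$$
(x-1)_+=O_{\rm P}(N^{-1/2}).\tag{A.5}
$$

*Step 3: diagonal entries.* Let $x_j:=G_j^\top R^{(j)}G_j$ and $a_j:=(A_1)_{jj}$. On $E$, the Sherman–Morrison formula gives

$$
a_j=\frac1{1-\nu_jx_j}=\frac{1+t_j}{1-t_j(x_j-1)}>0,\qquad RZ_j=a_jR^{(j)}Z_j.\tag{A.6}
$$

By interlacing, $|x-\operatorname{tr}R^{(j)}|\le\|R\|$. Hence (A.1) and (A.4) yield $\mathrm E[\mathbb I_E(x_j-x)^4]\le C/N^2$. As $S_4\le t_1^2N=o(N^2)$, it follows that

$$
\max_jt_j|x_j-x|=o_{\rm P}(1),\qquad\sum_jt_j^2|x_j-x|=O_{\rm P}(\sqrt N).\tag{A.7}
$$

By (A.5)–(A.7), the event $E_*:=E\cap\{a_j\le2(1+t_j)\text{ for all }j\}$ has probability tending to one.

*Step 4: proof of (iv).* For $J=\{j,l\}$ with $j\ne l$, the Woodbury formula gives

$$
(A_1)_{JJ}=\big(I_2-Z_J^\top R^{(J)}Z_J\big)^{-1},\qquad(A_2)_{JJ}=(A_1)_{JJ}\,Z_J^\top(R^{(J)})^2Z_J\,(A_1)_{JJ}.
$$

In particular, $(A_1)_{jl}=\det((A_1)_{JJ})\,Z_j^\top R^{(J)}Z_l$, and both the determinant and $(A_1)_{jl}^2$ lie in $[0,a_ja_l]$. Write $y_{jl}:=G_j^\top R^{(J)}G_l$, and define $\tilde y_{jj},\tilde y_{jl},\tilde y_{ll}$ likewise with $(R^{(J)})^2$. On $E_*$,

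$$
\sqrt{\nu_j\nu_l}\,|(A_1)_{jl}|\le4t_jt_l|y_{jl}|,\qquad
\sqrt{\nu_j\nu_l}\,|(A_2)_{jl}|\le8t_jt_l\big\{|\tilde y_{jl}|+|y_{jl}|(t_j\tilde y_{jj}+t_l\tilde y_{ll})\big\}.
$$

Gaussian moments, the Cauchy–Schwarz inequality and (A.4) then give

$$
\nu_j\nu_l\,\mathrm E[\mathbb I_{E_*}(A_1)_{jl}^2]\le Ct_j^2t_l^2/N,\tag{A.8}
$$

$$
\nu_j\nu_l\,\mathrm E[\mathbb I_{E_*}(A_2)_{jl}^2]\le Ct_j^2t_l^2\Big(\frac{N+S_4}{N^4}+\frac{t_j^2+t_l^2}{N^3}\Big).
$$

On the diagonal, (A.6) gives $\nu_ja_j\le2t_j$ and $\nu_j(A_2)_{jj}\le4t_j^2G_j^\top(R^{(j)})^2G_j$ on $E_*$. Summing and using $S_2\le N$, we obtain

$$
\|\Omega^{1/2}A_1\Omega^{1/2}\|_F^2=O_{\rm P}(S_2),\qquad N^2\|\Omega^{1/2}A_2\Omega^{1/2}\|_F^2=O_{\rm P}(S_2+S_4).
$$

Since $S_2+S_4\le\sum_jt_j^2(1+t_j)^2=\|\Omega(1-\Omega)^{-2}\|_F^2$, this proves (iv).

*Step 5: proof of (ii).* Append to $Z$ an independent row $\zeta\sim\mathcal N(0,\Omega)$. Let $R^+$ be the resolvent at $z$ of the enlarged Gram matrix, and let $r^+$ be its new diagonal entry. The extra row increases $\psi(1)$ by $1=o(N(1-\nu_1))$, so Step 1 shows that $R^+$ is positive definite and satisfies (A.4) with probability tending to one.

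By orthogonal invariance, given the spectrum of $R^+$, the variable $(N+1)r^+$ has mean $\operatorname{tr}R^+$ and variance at most $2\operatorname{tr}[(R^+)^2]$. By interlacing, $\operatorname{tr}R^+\le x+\|R^+\|$. Therefore

$$
Nr^+\le x+O_{\rm P}(N^{-1/2}).
$$

On the other hand, the Schur complement formula and Step 4 give

$$
1/r^+=z-\zeta^\top A_1\zeta=z-\sum_j\nu_ja_j+O_{\rm P}(\sqrt N).
$$

By (A.6), $\nu_ja_j\ge t_j+t_j^2(x_j-1)$. Together with (A.7), this gives

$$
1/(Nr^+)\le1+q(1-x)+O_{\rm P}(N^{-1/2}).
$$

Since $Nr^++1/(Nr^+)\ge2$, we deduce that $(1-q)(1-x)\le O_{\rm P}(N^{-1/2})$. With (A.5), this proves $x=1+O_{\rm P}(N^{-1/2})$, which is the first part of (ii).

Now choose $h$ with $N^{-1/2}\ll h\ll1-\nu_1$. The result just proved applies at $\omega=1\pm h$, with $\epsilon/2$ in place of $\epsilon$. Thus

$$
\operatorname{tr}R(\psi(1\pm h))=x\mp h+o_{\rm P}(h),\qquad\psi(1\pm h)=z\pm hN(1-q+o(1)).
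$$

The function $\operatorname{tr}R(\cdot)$ is convex, so its two difference quotients bracket its derivative $-\operatorname{tr}R^2$ at $z$. Hence $N\operatorname{tr}R^2=1/(1-q)+o_{\rm P}(1)$, which completes (ii).

*Step 6: proof of (i) and (iii).* We now know that $a_j=(1+t_j)(1+o_{\rm P}(1))$ uniformly in $j$. Therefore $a_j-1=\nu_ja_jx_j=t_jx_j(1+o_{\rm P}(1))$ uniformly in $j$. The upper bound in (i) follows from

$$
\|R\|\ge\frac{Z_1^\top RZ_1}{\|Z_1\|^2}=\frac{a_1-1}{\nu_1\|G_1\|^2}=\frac{1+t_1}N(1+o_{\rm P}(1)).
$$

Let $\mu\neq0$ and $u$ be deterministic vectors. Put $|u|_*^2:=\sum_jt_j(1+t_j)u_j^2$ and $\Lambda(u):=\sum_{j\ne l}u_j\mu_l(A_1)_{jl}$. The event $E_*$ is invariant under sign changes of the columns of $Z$. So the variables $\mathbb I_{E_*}(A_1)_{jl}$, $j<l$, are orthogonal in $L^2$, and (A.8) gives

$$
\Lambda(u)=O_{\rm P}\big(|u|_*|\mu|_*/\sqrt N\big).
$$

Taking $u=\mu$ and using $t_1=o(\sqrt N)$, we find $\mu^\top A_1\mu=(1+o_{\rm P}(1))\sum_j(1+t_j)\mu_j^2$.

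Next take $u_j=(1+t_j)\mu_j$, so that $|u|_*\le(1+t_1)|\mu|_*$. Since $\mathrm E[\mathbb I_E|x_j-x|]\le C/\sqrt N$,

$$
(Zu)^\top RZ\mu=\sum_ju_j\mu_j(a_j-1)+\Lambda(u)=(1+o_{\rm P}(1))|\mu|_*^2 .
$$

Also, $\|Zu\|^2/|\mu|_*^2$ is $\chi^2_N$. The Cauchy–Schwarz inequality gives

$$
N\mu^\top A_2\mu=N\|RZ\mu\|^2\ge(1+o_{\rm P}(1))|\mu|_*^2=(1+o_{\rm P}(1))\,\mu^\top\Omega(1-\Omega)^{-2}\mu .
$$

So, for $M=\mu\mu^\top$, both inequalities in (iii) hold with $\frac12$ in place of $\frac14$, with probability tending to one uniformly in $\mu$. A general $M$ is a sum of such terms. By Markov's inequality, with probability tending to one, the terms for which an inequality fails contribute at most half of its right-hand side. This proves (iii). ∎

## Appendix B. Technical proofs for Section 3

Fix $\xi\in(0,1)$. The singular values of an $n\times k$ standard normal matrix lie within $\sqrt k+t$ of $\sqrt n$ with probability at least $1-2e^{-t^2/2}$ (Davidson and Szarek, 2001, Theorem II.13). Hence, for some $C_1=C_1(\xi)$ and all $k\le n$, with probability at least $1-\xi$,

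$$
\big\|\Sigma_{11}^{-1/2}(Y^\top Y/n)\Sigma_{11}^{-1/2}-I_k\big\|\le C_1\sqrt{k/n}.
$$

With the constants of Lemma 2.2, suppose that

$$
L\ge\max\{5L_0,\ 32/\delta,\ 2/c_0,\ 2C_1\}\tag{B.1}
$$

and that $N>L^2k$. Then, with probability at least $1-\xi$,

$$
Y^\top Y\succeq\tfrac n2\Sigma_{11}\qquad\text{and}\qquad\sigma\le\hat\sigma\le\big(1+2L\sqrt{k/n}\big)\sigma.\tag{B.2}
$$

Since $N>L_0^2$, the regular values form a half-line $[\omega_0,\infty)$ with $\omega_0>\nu_1$.

**Lemma B.1.** *If the conclusions of Lemma 2.2 hold at $\omega_0$, then $\hat z>\psi(\omega_0)$ and $\hat\nu\le\nu_1$.*

**Proof.** Put $z_0=\psi(\omega_0)$. One of the two regularity conditions is an equality at $\omega_0$. If it is the first, then $\hat r(z_0)\le3\delta/32<\delta/8$. If it is the second, then

$$
z_0-\ell_1\le2L_0\sqrt N\,\omega_0\le4L_0\sqrt N\,\hat\omega(z_0).
$$

In both cases (3.1) fails at $z_0$, so $\hat z>z_0$.

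For $z\ge z_0$, we have $\hat r(z)\ge\delta/32$, hence $\hat\omega'(z)\le L/N$. The function $\hat\omega(z)-L(z-\ell_1)/N$ is therefore nonincreasing on $[z_0,\infty)$. Its value at $z_0$ is at most $\omega_0+(\frac12-Lc_0)(\omega_0-\nu_1)\le\nu_1$. ∎

**Proof of Theorem 3.1.** The matrices $A_a(\hat z)$ are functions of $(Y,Z)$. Under $\mathcal H_0$, Lemma 2.1 shows that $Q_{a,0},\dots,Q_{a,m}$ are i.i.d. given $(Y,Z)$. Hence $\mathrm E[\phi_a]\le1/(m+1)\le\alpha/3$ for $a=1,2$, whatever the value of $L$.

Take $\xi=\alpha/6$ and $L$ as in (B.1). By Lemma B.1 and (B.2), we have $\hat\nu\le\nu_1\le\sigma\le\hat\sigma$ with probability at least $1-\alpha/3$. Hence $\mathrm E[\phi_3]\le\alpha/3$. ∎

## Appendix C. Technical proofs for Section 4

We first relate the regression parameters to the principal angles. The basic identity is

$$
\Sigma=\operatorname{diag}(0,\Omega)+HH^\top,\qquad H:=\binom{I_k}{B}\Sigma_{11}^{1/2}.\tag{C.1}
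$$

Let $v_1,\dots,v_d$ be orthonormal eigenvectors of $\Omega$ for $\nu_1,\dots,\nu_d$, viewed also as vectors of $\mathcal V_0^\perp$. Put

$$
s_j:=v_j^\top B\Sigma_{11}B^\top v_j,\qquad p_{ij}:=(\theta_i^\top v_j)^2,\qquad\pi_j:=\sum_{i\le k}p_{ij}.
$$

**Lemma C.1.** *Suppose that $\lambda_k=1$ and $\lambda_{k+j}=\rho_j$ for all $j$. Then:*

(a) $\sigma\le1$, $\nu_j\le\lambda_j$, $D=\sum_j\pi_j$ *and* $\tilde D\le\sum_j\pi_j(1-\pi_j)$;

(b) $s_j\ge(1-\nu_j)^2\pi_j$ *if* $\nu_j\le1$, *and* $s_j\ge(\nu_j-\rho_1)^2(1-\pi_j)$ *if* $\nu_j\ge\rho_1$;

(c) *if $\nu_1<1$, then* $\sum_js_j/(1-\nu_j)\ge1-\sigma$;

(d) $\sqrt{s_1}\ge\sqrt{\min(\sigma,\nu_1)}-\sqrt{1-g}$;

(e) *if $\nu_1<1$ and $s_j\le(1-\nu_j)^2/2$ for all $j$, then* $\|\Omega(1-\Omega)^{-2}\|_F^2\le162F_\rho^2$.

**Proof.** (a) The first two claims follow from interlacing and (C.1). Let $\Pi$ be the compression of $\sum_{i\le k}\theta_i\theta_i^\top$ to $\mathcal V_0^\perp$. Its nonzero eigenvalues are the nonzero $\sin^2\varphi_i$, and its diagonal entries in the basis $(v_j)$ are the $\pi_j$. So $D=\operatorname{tr}\Pi$ and $\tilde D=\operatorname{tr}\Pi-\operatorname{tr}\Pi^2\le\sum_j(\pi_j-\pi_j^2)$.

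(b) We have $v_j^\top\Sigma v_j=\nu_j+s_j$ and $v_j^\top\Sigma^{-1}v_j=1/\nu_j$. Hence

$$
s_j=\sum_{i=1}^p\frac{(\lambda_i-\nu_j)^2}{\lambda_i}\,p_{ij}.\tag{C.2}
$$

The function $\lambda\mapsto(\lambda-\nu_j)^2/\lambda$ decreases up to $\nu_j$ and increases afterwards. Keeping only the terms $i\le k$, or only the terms $i>k$, gives (b).

(c) Put $\tilde H:=\operatorname{diag}(I_k,1-\Omega)^{-1/2}H$. The matrix $\Sigma-I_p$ has $k$ nonnegative eigenvalues and is congruent to $\tilde H\tilde H^\top-I_p$. By Sylvester's law of inertia,

$$
I_k\preceq\tilde H^\top\tilde H=\Sigma_{11}+\Sigma_{11}^{1/2}B^\top(1-\Omega)^{-1}B\Sigma_{11}^{1/2}.
$$

The last term is positive semidefinite with trace $\sum_js_j/(1-\nu_j)$. Evaluating at an eigenvector of $\Sigma_{11}$ for $\sigma$ gives (c).

(d) The space $\mathcal V_0\oplus\mathbb Rv_1$ has dimension $k+1$, so it contains a unit vector $u=(u_1,tv_1)$ with $u^\top\Sigma u\le1-g$. By (C.1) and the triangle inequality,

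$$
(u^\top\Sigma u)^{1/2}\ge(\nu_1t^2+u_1^\top\Sigma_{11}u_1)^{1/2}-|t|\sqrt{s_1}\ge\sqrt{\min(\sigma,\nu_1)}-\sqrt{s_1}.
$$

(e) Fix $j$, and put $y:=1/\nu_j-1$ and $y_i:=1/\lambda_i-1$, so that $\sum_ip_{ij}y_i=y$. For $i\le k$, we have $-y_i\le(\lambda_i-\nu_j)^2/(\lambda_i(1-\nu_j))$. By (C.2),

$$
\sum_{i>k}p_{ij}y_i\le y+\frac{s_j}{1-\nu_j}\le\frac{3y}2 .
$$

By (b), $\sum_{i>k}p_{ij}=1-\pi_j\ge1/2$. The function $h(y):=y^{-2}+2y^{-3}+y^{-4}$ is convex and decreasing, and $h(1/\nu-1)=\nu^2/(1-\nu)^4$. Jensen's inequality gives

$$
\sum_{i>k}p_{ij}h(y_i)\ge h(3y)/2\ge h(y)/162 .
$$

Sum over $j$ and use $\sum_jp_{ij}\le1$. ∎

**Proof of Theorem 4.1.** The test is scale invariant, and $n_\rho$, $\varepsilon_\rho^2$ and $1/g$ are nondecreasing in each $\rho_j$. We may therefore assume that $\lambda_k=1$ and $\lambda_{k+j}=\rho_j$. Take $\xi=\min(\alpha/6,\beta/4)$ and $L$ as in (B.1), and put $\tau:=g/(40L)$. Throughout, $C$ is taken large enough. Since $ng^2\ge Ck$, this makes $\tau\sqrt{n/k}$ as large as needed and $N/n$ as close to one as needed.

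*Step 1: locating $\hat z$.* Let $\eta:=\eta_\rho((1-\delta)n)$. Put $\bar\eta:=\eta$ if $\eta>\delta g/4$, and $\bar\eta:=0$ otherwise. In both cases,

$$
\sum_j\frac{\rho_j^2}{(1+\bar\eta-\rho_j)^2}\le(1+\delta/4)^2(1-\delta)n\le(1-\delta/2)n .
$$

Define

$$
\omega_+:=(1+\tau)\max(\nu_1,1+\bar\eta),\qquad
\omega_-:=\begin{cases}\max(\omega_0,1-g/2)&\text{if }\sigma\ge1-g/4,\\ \omega_0&\text{otherwise.}\end{cases}
$$

We have $\omega_+-\nu_1\ge\tau\omega_+/2$. Each of the first $k$ terms of $Nq(\omega_+)$ is at most $1/\tau^2$, and $\nu_{k+j}\le\rho_j$ by Lemma C.1(a). Hence

$$
Nq(\omega_+)\le k/\tau^2+(1-\delta/2)n\le(1-\delta/4)N .
$$

So $\omega_-\le\omega_+$, and both are regular. From now on, we work on the event where (B.2) holds and where the conclusions of Lemma 2.2 hold at $\omega_-$ and $\omega_+$ with $M=B\Sigma_{11}B^\top$. This event depends only on $(Y,Z)$ and has probability at least $1-3\xi$. On it, $\hat\sigma\le\sigma+\tau/2$.

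At $z=\psi(\omega_+)$, we have $\hat r\ge\delta/4-\delta/32$, $z-\ell_1\ge c_0N\tau\hat\omega/3$ and $\hat\omega\ge1+\tau/2\ge\hat\sigma$. So (3.1) holds there. At $z=\psi(\omega_-)$, (3.1) fails. This is Lemma B.1 if $\omega_-=\omega_0$, and otherwise $\hat\omega<1-g/4\le\hat\sigma$. Consequently,

$$
\psi(\omega_-)<\hat z\le\psi(\omega_+).\tag{C.3}
$$

*Step 2: three sufficient conditions.* Put $F_-:=\|\Omega(\omega_--\Omega)^{-2}\|_F$ and $C_2:=128C_0m/\xi$. We claim that $\phi^*$ rejects with conditional probability at least $1-\xi$, given $(Y,Z)$, if any of the following holds:

$$
\sum_j\frac{s_j}{\omega_+-\nu_j}\ge C_2\sqrt{k/n},\tag{P1}
$$

$$
\sum_j\frac{s_j}{(\omega_+-\nu_j)^2}\ge C_2\sqrt k\,F_-/n,\tag{P2}
$$

$$
\nu_1-2L(\omega_+-\nu_1)>\sigma+\tau/2.\tag{P3}
$$

By (C.3) and Lemma 2.2(i)–(ii), $\hat\omega(\hat z)\ge\nu_1$ and $\hat z-\ell_1\le2N(\omega_+-\nu_1)$. So (P3) implies $\phi_3=1$.

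For $a=1,2$, put $\mu_a:=\operatorname{tr}(A_a(\hat z)BY^\top YB^\top)$ and $f_a:=\|\Omega^{1/2}A_a(\hat z)\Omega^{1/2}\|_F$. By Lemma 2.1, each difference $Q_{a,0}-Q_{a,i}$ has conditional mean $\mu_a$ and conditional variance at most $4kf_a^2+4\mu_af_a$. By Chebyshev's inequality and a union bound, $\phi_a=1$ with conditional probability at least $1-\xi$ whenever

$$
\mu_a/f_a\ge8m\sqrt k/\xi.\tag{C.4}
$$

By (C.3) and monotonicity, we may bound $\mu_a$ from below at $\psi(\omega_+)$ and $f_a$ from above at $\psi(\omega_-)$. Lemma 2.2(iii)–(iv) and (B.2) give

$$
\frac{\mu_1}{f_1}\ge\frac n{8C_0\|\Omega(\omega_--\Omega)^{-1}\|_F}\sum_j\frac{s_j}{\omega_+-\nu_j},\qquad
\frac{\mu_2}{f_2}\ge\frac n{8C_0\,\omega_+F_-}\sum_j\frac{s_j\nu_j}{(\omega_+-\nu_j)^2}.
$$

The norm in the first bound is at most $\sqrt n$, so (P1) implies (C.4) for $a=1$. That norm is also at most $\omega_+F_-$. Adding the two bounds then gives

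$$
\frac{\mu_1}{f_1}+\frac{\mu_2}{f_2}\ge\frac n{8C_0F_-}\sum_j\frac{s_j}{(\omega_+-\nu_j)^2}.
$$

So (P2) implies (C.4) for $a=1$ or $a=2$. This proves the claim.

*Step 3: one of the conditions always holds.* If $\nu_1\ge1+\bar\eta+g$, the left side of (P3) is $\nu_1(1-g/20)\ge1+9g/10$, and (P3) holds. We may thus assume that $\nu_1<1+\Delta$, with $\Delta:=g+\bar\eta$. Then $\omega_+\le1+3\Delta$.

Suppose first that $\bar\eta>0$. Then we are in case (i) of the theorem, and $\Delta\le5\eta/\delta$. Use the first bound of Lemma C.1(b) when $\nu_j\le1-g/2$, and the second one otherwise. In both cases,

$$
\frac{s_j}{\omega_+-\nu_j}\ge\frac{g^2/4}{g/2+3\Delta}\,\pi_j(1-\pi_j).
$$

The sum over $j$ is at least $\delta g^2\tilde D/(70\eta)\ge(\delta C/70)\sqrt{k/n}$, so (P1) holds.

Suppose now that $\bar\eta=0$. Both cases of the theorem then give $D\ge C\sqrt kF_\rho/n$. Note that (P1) holds as soon as its left side is at least $g/256$. There are four possibilities.

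1. *$\sigma<1-g/4$ and $\nu_1\ge1-\tau$.* Then $\omega_+-\nu_1\le3\tau$. The left side of (P3) is at least $1-7L\tau>1-g/4+\tau/2$, so (P3) holds.

2. *$\sigma<1-g/4$ and $\nu_1<1-\tau$.* Then $\omega_+-\nu_j\le2(1-\nu_j)$. By Lemma C.1(c), the left side of (P1) is at least $g/8$.

3. *$\sigma\ge1-g/4$ and $\nu_1>1-3g/4$.* Then $\omega_+-\nu_1\le4g$, and $s_1\ge g^2/64$ by Lemma C.1(d). So (P1) holds.

4. *$\sigma\ge1-g/4$ and $\nu_1\le1-3g/4$.* Then $\omega_+-\nu_j\le2(1-\nu_j)$ and $\omega_--\nu_j\ge(1-\nu_j)/3$. If $s_j>(1-\nu_j)^2/2$ for some $j$, that term alone exceeds $3g/16$ in (P1). Otherwise, Lemma C.1(e) gives $F_-\le9\sqrt{162}\,F_\rho$. By Lemma C.1(a)–(b), the left side of (P2) is at least $D/4$, so (P2) holds.

In all cases the power is at least $1-4\xi\ge1-\beta$. ∎

The lower bounds need two more lemmas. The first constructs alternatives in $\mathcal C(\rho)$.

**Lemma C.2.** *Let $\Sigma_{11}=I_k$ and $B=ba^\top$, where $\|a\|=1$ and $b\ne0$. Suppose that $\nu_j\le\rho_j$ for all $j$ and that $b^\top(1-\Omega)^{-1}b\le g/2$. Then $\Sigma\in\mathcal C(\rho)$ and $\tilde D\ge\|(1-\Omega)^{-1}b\|^2/9$.*

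**Proof.** By interlacing, $\lambda_k\ge1$. By (C.1) and Weyl's inequality, $\lambda_{k+j}\le\nu_j$. So $\Sigma\in\mathcal C(\rho)$.

Let $\lambda>1$ solve $1-1/\lambda=b^\top(\lambda-\Omega)^{-1}b$. Then $\lambda\le1/(1-g/2)\le1+g$. The vector $(a,\lambda(\lambda-\Omega)^{-1}b)$ is an eigenvector of $\Sigma$ for $\lambda$, and the vectors of $\mathcal V_0$ orthogonal to $a$ are eigenvectors for the eigenvalue one. Together they span the principal subspace. Thus there is a single nonzero angle $\varphi$, and $\tan\varphi=\|\lambda(\lambda-\Omega)^{-1}b\|$.

Put $e:=\|(1-\Omega)^{-1}b\|^2$, which is at most $1/2$. Since $\frac1{2(1-\nu_j)}\le\frac\lambda{\lambda-\nu_j}\le\frac1{1-\nu_j}$, we have $e/4\le\tan^2\varphi\le e$. Hence $\tilde D=\tan^2\varphi/(1+\tan^2\varphi)^2\ge e/9$. ∎

For the second lemma, let $Y$ ($n\times k$), $G$ ($n\times d$) and $h$ ($n\times1$) have standard normal entries. Let $a$ be uniform on $\{\pm k^{-1/2}\}^k$, and let $w\in\mathbb R^d$ have fixed moduli $|w_j|$ and uniformly random signs. All these variables are independent. Denote by $\mathrm P_{\gamma,\kappa}$ the law of

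$$
\big(Y,\ G+(\gamma h+\kappa Ya)w^\top\big),\qquad\gamma\in\{0,1\},\ \kappa\ge0 .
$$

Multiply the second component on the right by $\Omega_0^{1/2}$, for a fixed positive definite $\Omega_0$. Given $(a,w)$, the result is a Gaussian sample with

$$
\Sigma_{11}=I_k,\qquad B=\kappa fa^\top,\qquad\Omega=\Omega_0+\gamma ff^\top,\qquad\text{where }f:=\Omega_0^{1/2}w.\tag{C.5}
$$

**Lemma C.3.** *Fix $\delta,\xi\in(0,1)$. There are $c_1\in(0,1)$ and $n_1$, depending only on $\delta$ and $\xi$, such that the following holds whenever $n\ge\max(n_1,k)$ and $n\kappa^2\|w\|_4^2\le c_1\sqrt k$.*

(a) *The total variation distance between $\mathrm P_{0,\kappa}$ and $\mathrm P_{0,0}$ is at most $\xi$.*

(b) *If also $(1+\delta/2)n\|w\|_4^4\le1$, then the total variation distance between $\mathrm P_{1,\kappa}$ and $\mathrm P_{1,0}$ is at most $\xi$. Moreover, every test satisfies $\mathrm E_{1,0}[\phi]\le\xi+2\delta^{-1/4}(\mathrm E_{0,0}[\phi])^{1/2}$.*

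**Proof.** For $n_1$ large, each of the events $\|Y\|\le3\sqrt n$ and $\|h\|^2\le(1+\delta/8)n$ has probability at least $1-\xi/4$. Condition $h$ on the second event, which changes each law by at most $\xi/4$ in total variation. Fix $Y$ in the first event.

Let $\mathcal L_\kappa$ be the density, given $Y$, of the second component with respect to the law of $G$. With tildes denoting independent copies, Gaussian integration gives

$$
\mathrm E_G(\mathcal L_\kappa-\mathcal L_0)^2=\mathrm E\big[e^{T_0}\big(e^{T_1+T_2+T_3}-e^{T_1}-e^{T_2}+1\big)\big],\qquad\mathrm E_G\mathcal L_0^2=\mathrm Ee^{T_0},
$$

where

$$
(T_0,T_1,T_2,T_3):=\big(\gamma h^\top\tilde h,\ \gamma\kappa\tilde h^\top Ya,\ \gamma\kappa h^\top Y\tilde a,\ \kappa^2a^\top Y^\top Y\tilde a\big)\,w^\top\tilde w .
$$

Say that $V$ has proxy $v^2$ if $\mathrm Ee^{sV}\le e^{s^2v^2/2}$ for all real $s$. If $V_1$ and $V_2$ are independent with proxies $v_1^2$ and $v_2^2$, then

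$$
\mathrm Ee^{sV_1V_2}\le\mathrm Ee^{s^2v_1^2V_2^2/2}\le(1-s^2v_1^2v_2^2)^{-1/2}\qquad\text{for }|s|v_1v_2<1 .
$$

A random sign has proxy $1$, and a coordinate of a uniform unit $n$-vector has proxy $1/n$. Hence $w^\top\tilde w$, $h^\top\tilde h$, $\tilde h^\top Ya$ and $a^\top Y^\top Y\tilde a$ have proxies $\|w\|_4^4$, $(1+\delta/8)^2n$, $11n$ and $81n^2/k$, respectively. In both (a) and (b), it follows that $1\le\mathrm Ee^{sT_i}\le(1-s^2\tau_i^2)^{-1/2}$ for $|s|\tau_i<1$, with

$$
\tau_0^2=1-\delta/7,\qquad\tau_1^2=\tau_2^2=11c_1,\qquad\tau_3^2=81c_1^2 .
$$

So $e^{T_0}$ is bounded in $L^s$ for some $s>1$ depending only on $\delta$. As $c_1\to0$, the variables $e^{T_1},e^{T_2},e^{T_3}$ tend to one in every $L^s$, uniformly in the other parameters. By Hölder's inequality, $\mathrm E_G(\mathcal L_\kappa-\mathcal L_0)^2\le\xi^2/4$ for $c_1$ small enough. Adding the three truncation errors gives both total variation bounds.

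The last claim follows from the Cauchy–Schwarz inequality, since $\mathcal L_0$ does not depend on $Y$ and $\mathrm E_G\mathcal L_0^2\le(7/\delta)^{1/2}$. ∎

**Proof of Theorem 4.2.** Put $u:=(1+\delta)n$ and $\eta:=\eta_\rho(u)$. Take $C\ge\max(n_1,2/\delta,32)$. We use two constructions.

*First construction: a random rotation.* In (C.5), take $\gamma=0$, $\kappa=1$, $\Omega_0=\operatorname{diag}(\rho)$ and

$$
w_j^2=\frac{e_1\rho_j}{F_\rho^2(1-\rho_j)^2},\qquad e_1:=\min\Big\{\frac14,\frac{c_1\sqrt kF_\rho}n\Big\}.
$$

With $b=f$, we have $\|w\|_4^2=e_1/F_\rho$ and $\|(1-\Omega)^{-1}b\|^2=e_1$. Using the Cauchy–Schwarz inequality for the second bound,

$$
b^\top(1-\Omega)^{-1}b\le\min\{e_1,\ e_1\sqrt{n_\rho}/F_\rho\}.
$$

This is at most $g/2$ if $\rho_1\le1/2$. It is also at most $g/2$ if $n_\rho\le8n$, since then $e_1\sqrt{n_\rho}/F_\rho\le\sqrt{8k/n}$. In either case, Lemma C.2 shows that $\mathrm P_{0,1}$ corresponds to a mixture of alternatives in $\mathcal C(\rho)$ with $\tilde D\ge e_1/9$. The law $\mathrm P_{0,0}$ corresponds to a null distribution. By Lemma C.3(a), the power is at most $\alpha+\xi$ at one of these alternatives.

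*Second construction: a rotation toward a hidden spike.* Suppose that $\rho_1>1/2$ and $\eta>0$. Put $\eta_1:=\min(\eta,1)$ and $\rho_{d+1}:=\rho_d$. In (C.5), take $\gamma=1$ and

$$
\Omega_0=\frac{\rho_1}{1+\eta_1}\operatorname{diag}(\rho_2,\dots,\rho_{d+1}),\qquad w_j^2=\frac{t_j}S,\qquad t_j:=\frac{\rho_{j+1}}{1+\eta_1-\rho_{j+1}},\qquad S:=\sum_jt_j^2 .
$$

Then $\|w\|_4^4=1/S$. By the definition of $\eta$, and since $g^{-2}\le\delta n/2$,

$$
S\ge\Big(\frac{1+\eta}{1+\eta_1}\Big)^2(u-g^{-2})\ge\Big(\frac{1+\eta}{1+\eta_1}\Big)^2(1+\delta/2)n.\tag{C.6}
$$

Let $\Phi(x):=f^\top(x-\Omega_0)^{-1}f$. As $\Phi(\rho_1)=\sum_jt_jw_j^2=1$, the matrix $\Omega=\Omega_0+ff^\top$ has largest eigenvalue $\nu_1=\rho_1$, with unit eigenvector $v_1$ proportional to $(\rho_1-\Omega_0)^{-1}f$. By interlacing, $\nu_j\le\rho_j$ for $j\ge2$. In particular, $\mathrm P_{1,0}$ corresponds to a mixture of null distributions.

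Define the nonrandom quantities

$$
\Delta_0:=\rho_1-\|\Omega_0\|\ge(g+\eta_1)/4,\qquad J:=f^\top(\rho_1-\Omega_0)^{-2}f\le1/\Delta_0 ,
$$

and choose

$$
\kappa^2:=e_2g^2J,\qquad e_2:=\min\Big\{\frac1{10},\frac{c_1\sqrt k\,\eta}{8\sqrt n\,g^2}\Big\},\qquad b:=\kappa f .
$$

Since $(v_1^\top f)^2=1/J$, we have $\|(1-\Omega)^{-1}b\|^2\ge(v_1^\top b)^2/g^2=e_2$. Moreover,

$$
1-\Phi(1)=g\,f^\top(1-\Omega_0)^{-1}(\rho_1-\Omega_0)^{-1}f\ge\frac{gJ\Delta_0}{\Delta_0+g}\ge\frac{gJ}5 .
$$

The Sherman–Morrison formula then gives

$$
b^\top(1-\Omega)^{-1}b=\frac{\kappa^2\Phi(1)}{1-\Phi(1)}\le5e_2g\le\frac g2 .
$$

By Lemma C.2, $\mathrm P_{1,\kappa}$ corresponds to a mixture of alternatives in $\mathcal C(\rho)$ with $\tilde D\ge e_2/9$.

Finally, (C.6) gives $\Delta_0\sqrt S\ge\eta\sqrt n/8$, so that

$$
n\kappa^2\|w\|_4^2\le\frac{ne_2g^2}{\Delta_0\sqrt S}\le c_1\sqrt k .
$$

By (C.6) and Lemma C.3(b), the power is at most $\alpha+\xi$ at one of these alternatives.

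*Proof of (i).* Up to constants and truncation at one, $e_1$ and $e_2$ are the two terms of $\varepsilon_\rho^2(u)$. It remains to check that a construction is available for a dominant term. The definition of $\eta$ implies

$$
\eta\le F_\rho/\sqrt u\qquad\text{and}\qquad g^2F_\rho^2\le n_\rho\le(1+\eta/g)^2u .
$$

If $\rho_1\le1/2$, the second term is at most four times the first, and the first construction applies. If $\rho_1>1/2$ and $\eta>g$, the first term is at most twice the second, and the second construction applies. If $\rho_1>1/2$ and $\eta\le g$, then $n_\rho\le8n$, so the first construction applies. So does the second, unless $\eta=0$, in which case the second term vanishes. This proves (i).

*Proof of (ii).* Take $\Omega_0=\operatorname{diag}(\rho_2,\dots,\rho_{d+1})$, and define $t_j$, $S$ and $w$ as above with $\eta_1=0$. Then $S\ge n_\rho-g^{-2}\ge(1+\delta/2)n$. The matrix $\Omega_0+ff^\top$ has largest eigenvalue one, and its $j$th eigenvalue is at most $\rho_j$ for $j\ge2$. Take $\kappa=0$, and rescale the last column of $Y$ so that $\Sigma_{11}=\operatorname{diag}(1,\dots,1,\rho_1)$.

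The law $\mathrm P_{0,0}$ then corresponds to $\operatorname{diag}(\Sigma_{11},\Omega_0)\in\mathcal H_0$. The law $\mathrm P_{1,0}$ corresponds to a mixture over the matrices $\operatorname{diag}(\Sigma_{11},\Omega_0+ff^\top)$, each of which belongs to $\mathcal C(\rho)$ and has $D=1$. The last claim of Lemma C.3(b) concludes the proof. ∎

**Proof of Corollary 4.1.** Take $\xi<1-\alpha-\beta$, let $C\ge1$ exceed the constants $C$ of Theorems 4.1 and 4.2, and put $n_0=4C$. Since $\tilde D\le1/4$, we always have $e_n^*(\rho)\le1/4$. If $ng^2\ge C$, the result follows from Theorems 3.1, 4.1 and 4.2.

Otherwise $\rho_1>1/2$, so $F_\rho\ge1/(2g^2)$ and $\varepsilon_\rho^2((1-\delta)n)\ge1/(2C)$. The upper bound is then trivial. For the lower bound, a test based on $n$ observations is also a test based on $n'=\lceil C/g^2\rceil$ observations. Since $\varepsilon_\rho^2((1+\delta)n')\ge1/(8C)$, Theorem 4.2(i), applied with $n'$, bounds $e_n^*(\rho)$ below by a constant. ∎

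**Proof of Corollary 4.2.** If $\gamma<1$, choose $\delta<1-\gamma$. Eventually $n_\rho\le(1-\delta)n$, and $F_\rho\le\sqrt{n_\rho}/g$ gives $\varepsilon_\rho^2((1-\delta)n)=O\big(\sqrt{k/(ng^2)}\big)\to0$. Theorems 3.1 and 4.1(ii) thus apply eventually for every fixed $\alpha=\beta$. Letting these numbers tend to zero slowly enough gives the required tests.

If $\gamma>1$, choose $\delta\in(0,1)$ with $1+\delta<\gamma$. By Theorem 4.2(ii), any sequence of tests whose levels tend to zero has minimal power tending to zero. ∎
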